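\documentclass[noamsfonts]{amsproc}
\usepackage{amssymb}
\title[Leading Coefficients and Primitive Ideals]{The Leading Coefficients of Kazhdan-Lusztig\\ Polynomials and the Primitive Ideals of $U(\mathfrak{sl}_N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every leading coefficient $\mu(y,w)$ of $\mathfrak S_n$ can be read off from two adjacent two-sided cells of $\mathfrak S_{n^2}$. It is nonzero exactly when one explicit primitive ideal contains another, and it is the number of indecomposable summands of an explicit translate of a simple highest weight module. As consequences, the indecomposability conjecture of Kildetoft and Mazorchuk fails for almost all simple modules of the principal block of $\mathfrak{sl}_N$, and in type $A$ the inclusion order of primitive ideals differs from the inclusion order of orbital varieties.
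\end{abstract}

\maketitle

\def\gs{\mathfrak S}
\def\l{\lambda}
\def\ca{\mathcal A}
\def\co{\mathcal O}
\def\bt{\mathbf T}
\def\ann{\operatorname{Ann}}

In [X], Xi asks for the values of the coefficients $\mu(y,w)$ and for the pairs on which they are nonzero. For the permutation group he proves that $\mu(y,w)\le 1$ when $y<w$ and $a(y)<a(w)$. In general the coefficients exceed 1 [MW], and they even grow at least exponentially [GLTV]. One reason for asking these questions is that the edges between different two-sided cells govern the inclusions of primitive ideals and the translates of simple modules. It has been expected that in type $A$ these objects behave better than the coefficients do. Two conjectures express this.

(I) An indecomposable projective functor sends a simple module of the principal block of $\mathfrak{sl}_N$ to an indecomposable module or to zero. This is the indecomposability conjecture of [KM]. It was verified in small rank in [CMZ], and it is a main ingredient of the approach to Kostant's problem in [KMM].

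(II) The inclusions of primitive ideals and the inclusions of orbital varieties define the same order on standard tableaux. This holds for $N\le 9$, see [Me] and [T]. That an inclusion of primitive ideals gives an inclusion of orbital varieties would follow from the irreducibility of associated varieties. Williamson [W] disproved the irreducibility, but his example lies in one two-sided cell and does not by itself decide (II).

We show that both conjectures are false, see Theorems 1.7 and 1.8. The common source is Theorem 1.6, which moves an arbitrary edge of the $W$-graph of $\gs_n$ to a position between two adjacent two-sided cells, where no other edge can interfere with it. The theorem also shows that Xi's second question is a special case of the inclusion problem for primitive ideals. We obtain no combinatorial formula for $\mu$, and we do not try to find counterexamples of smallest rank.

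The construction adds letters to a permutation in order to control its tableau. Lanini and McNamara [LM] used this idea to move any singularity into a single right cell. The example for (II) is built on the web of Khovanov and Kuperberg [KK], and its geometric treatment follows the point of view of [FoKK].

\section{Preliminaries}

In this section we fix notation, recall the known results that we use, and state the theorems.

\medskip

\noindent{\bf 1.1.} Let $S=\{s_1,\dots,s_{N-1}\}$ be the simple reflections of $\gs_N$, and let $L(w)$, $R(w)$ be the left and right descent sets. Let $H$ be the Hecke algebra over $\ca=\mathbf Z[v,v^{-1}]$, normalized by $T_s^2=1+(v-v^{-1})T_s$. The element $C_w$ is the unique bar invariant element of $T_w+\sum_y v^{-1}\mathbf Z[v^{-1}]T_y$. For $y<w$, the number $\mu(y,w)=\mu(w,y)$ is the coefficient of $v^{-1}T_y$ in $C_w$. For all other pairs it is 0. By [KL] we have

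\medskip

\noindent(a) $C_sC_w=\sum_{y:\,sy<y}\mu(y,w)C_y$ if $sw>w$.

\medskip

Write $C_xC_y=\sum_z h_{x,y,z}C_z$. For $J\subseteq S$, let $W_J$ be the subgroup generated by $J$, let $w_J$ be its longest element, and set $\pi_J=\sum_{w\in W_J}v^{2l(w)-l(w_J)}$. Then $C_{w_J}C_x=\pi_JC_x$ if $J\subseteq L(x)$. We also need the following fact (see [L, Ch.~9]).

\medskip

\noindent(b) Let $K\subseteq S$, let $a,x\in W_K$, and let $d$ be the shortest element of $dW_K$. Then $C_{da}C_x-\sum_{b\in W_K}h_{a,x,b}C_{db}$ is a combination of elements $C_g$ such that the shortest element of $gW_K$ is smaller than $d$.

\medskip

\noindent{\bf 1.2.} We write $x\le_L u$ if $C_u$ occurs in some element of $HC_x$, and define $\le_R$ similarly. These relations are transitive, since the $h_{x,y,z}$ have nonnegative coefficients. The neutral element is the smallest one.

Let $P(w),Q(w)$ be the Robinson-Schensted tableaux of $w$. Right cells are the fibers of $P$ and left cells are the fibers of $Q$. We have $s_k\in R(w)$ exactly when $k+1$ is in a lower row of $Q(w)$ than $k$, and likewise for $L(w)$ and $P(w)$. The {\it shape} of $w$ is the partition $\l$ formed by the column lengths of $P(w)$, so that $a(w)=\frac12\sum\l_j(\l_j-1)$. The following facts are standard; the second is Greene's theorem.

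\medskip

\noindent(a) If $x\le_R u$ and $x,u$ have the same shape, then $x\sim_R u$.

\medskip

\noindent(b) The largest size of a union of $k$ decreasing subsequences of $w$ is $\l_1+\dots+\l_k$. The same holds for increasing subsequences and the conjugate partition $\l'$.

\medskip

\noindent{\bf 1.3.} Let $\co_0$ be the principal block of category $\co$ for $\mathfrak{sl}_N(\mathbf C)$. Let $L_w$ be the simple module of highest weight $w\cdot 0$. Let $\theta_x$ be the indecomposable projective functor that sends the dominant Verma module to the projective cover of $L_x$. We use the standard gradings. Each block is the category of modules over a nonnegatively graded algebra with semisimple part of degree 0, and projective functors have graded lifts. For the following facts see [BG], [BGS], [J], [Str] and [V2].

\medskip

\noindent(a) The functors $\theta_x$ and $\theta_{x^{-1}}$ are biadjoint. The graded multiplicity of $L_z$ in $\theta_{x^{-1}}L_u$ is $h_{z,x,u}$.

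\medskip

\noindent(b) $\ann L_u\subseteq\ann L_x$ if and only if $x\le_L u$. By (a), this is equivalent to $\theta_{x^{-1}}L_u\ne0$.

\medskip

\noindent(c) Let $\co_J$ be an integral block with singularity $J$. Let $\theta^{\rm on}:\co_0\to\co_J$ and $\theta^{\rm out}:\co_J\to\co_0$ be the translation functors. They are biadjoint up to shifts, $\theta^{\rm out}\theta^{\rm on}=\theta_{w_J}$, and $\theta^{\rm on}\theta^{\rm out}$ is a sum of shifts of the identity with graded multiplicity $\pi_J$. The simple objects of $\co_J$ are the modules $L^J_z=\theta^{\rm on}L_z$ with $J\subseteq R(z)$, and $\theta^{\rm on}$ kills the other $L_z$. If $J\subseteq L(x)$, then $\theta_{x^{-1}}=\theta^{\rm out}\Phi$ for a graded projective functor $\Phi:\co_0\to\co_J$.

\medskip

\noindent{\bf 1.4.} Let $\mathfrak n_w$ be the span of the matrix units $E_{kl}$ with $k<l$ and $w(k)<w(l)$. Let $V_w$ be the closure of the union of the conjugates of $\mathfrak n_w$ by invertible upper triangular matrices. This is the closed {\it orbital variety} of $w$. It depends only on $Q(w)$, as does $\ann L_w$. Conjecture (II) says that $x\le_L u$ if and only if $V_u\subseteq V_x$.

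\medskip

\noindent{\bf 1.5.} A {\it word} is a sequence $f=f(1)\cdots f(N)$ of letters from $\{1,\dots,n\}$. Its weight $\nu$ counts the occurrences of each letter. Cut $1,\dots,N$ into consecutive blocks of sizes $\nu_1,\dots,\nu_n$, and let $J(\nu)$ be the set of simple reflections that preserve the blocks. Let $x_f\in\gs_N$ be the permutation obtained from $f$ by replacing the letters $j$, from left to right, by the numbers of the $j$-th block in decreasing order.

Let $y,w\in\gs_n$ satisfy $s_iy<y$ and $s_iw>w$. We regard $y$ and $w$ as words, and let $\bar y$ be the word obtained from $y$ by changing the letter $i+1$ to $i$. Set
$$p=1^{2n-2}\,2^{2n-4}\cdots(n-1)^2,\qquad x=x_{pw},\qquad u=x_{p\bar y}.$$
Here exponents denote repetition and $pw$ is the concatenation. Thus $x,u\in\gs_{n^2}$.

The results of this paper are the following three theorems.

\medskip

\noindent{\bf 1.6. Theorem.} Let $y,w,x,u$ be as in 1.5.

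(a) $\ann L_u\subseteq\ann L_x$ if and only if $\mu(y,w)\ne0$.

(b) $\theta_{x^{-1}}L_u$ is a direct sum of exactly $\mu(y,w)$ copies of one indecomposable module.

\medskip

{\bf Remark.} The condition on $s_i$ is no restriction. If $y\ne w$, then after taking inverses if necessary we have $P(y)\ne P(w)$. By [V1], some sequence of left star operations leads to a pair with different left descent sets. These operations preserve $\mu$, see [KL, \S4]. Hence the primitive spectrum of $U(\mathfrak{sl}_{n^2})$ decides the vanishing of every $\mu(y,w)$ of $\gs_n$.

\medskip

\noindent{\bf 1.7. Theorem.} Conjecture (I) is false for $\mathfrak{sl}_{100}$. Moreover, there is a constant $c>1$ such that the proportion of $g\in\gs_N$ for which some $\theta_hL_g$ has at least $c^N$ indecomposable summands tends to 1 as $N\to\infty$.

\medskip

\noindent{\bf 1.8. Theorem.} There are $x,u\in\gs_{324}$ such that $\ann L_u\subseteq\ann L_x$ and $V_u\not\subseteq V_x$. In particular, Conjecture (II) is false.

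\section{A description of $\mu(y,w)$ in terms of adjacent cells}

In this section we express $\mu(y,w)$ as a structure constant $h_{z,x,u}$, for an element $z$ that is determined by its right cell and its descents.

\medskip

\noindent{\bf 2.1.} Let $f$ have weight $\nu$ and put $J=J(\nu)$. Then $x_f=w_Jd_f$, where $d_f$ is the shortest element of $W_Jx_f$. Set $m_f=C_{w_J}T_{d_f}$ and $c_f=C_{x_f}$. As $f$ runs over the words of weight $\nu$, each of these two families is a basis of the right ideal $C_{w_J}H$. Let $\bt_N$ be the external direct sum of these ideals over all weights. We have
$$m_fT_{s_k}=\begin{cases}m_{fs_k}&\text{if }f(k)<f(k+1),\\ v\,m_f&\text{if }f(k)=f(k+1),\\ m_{fs_k}+(v-v^{-1})m_f&\text{if }f(k)>f(k+1).\end{cases}$$
The element $c_f$ is the unique bar invariant element of $m_f+\sum_g v^{-1}\mathbf Z[v^{-1}]m_g$. Both $c_f-m_f$ and $\overline{m_f}-m_f$ involve only words $g$ of weight $\nu$ with $d_g<d_f$. Such words satisfy $g(1)\le f(1)$.

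Let $f^k$ be the word obtained from $f$ by changing its $k$-th letter to $i$. Define
$$E\,m_f=\sum_{k:\,f(k)=i+1}v^{r_k}m_{f^k},$$
where $r_k$ is the number of letters $i$ to the right of position $k$, minus the number of letters $i+1$ to the right of position $k$. This is the usual Chevalley generator on tensor space. It commutes with $H$, as one checks on words of length two.

Let $\mathbf 1_\nu$ be the weakly increasing word of weight $\nu$, so that $m_{\mathbf 1_\nu}=C_{w_J}$. Assume that $\nu_{i+1}>0$. Let $f_0$ be obtained from $\mathbf 1_\nu$ by changing the last $i+1$ to $i$, and let $\l$ be the weight of $f_0$. The formulas above give
$$m_{\mathbf 1_\l}C_{w_J}=\pi_{J\cap J(\l)}\,E\,m_{\mathbf 1_\nu}.$$
So $Em_{\mathbf 1_\nu}$ is bar invariant. It also lies in $m_{f_0}+\sum_g v^{-1}\mathbf Z[v^{-1}]m_g$. Therefore

\medskip

\noindent(a) $E(C_{w_J}h)=c_{f_0}h$ for all $h\in H$.

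\medskip

\noindent{\bf Lemma 2.2.} For any words $p,f,g$, the coefficient of $c_{pg}$ in $Ec_{pf}$ equals the coefficient of $c_g$ in $Ec_f$.

\medskip

{\it Proof:} By induction we may assume that $p$ is a single letter $b$. Let $\bt_{\le b}\subseteq\bt_N$ be the span of the $m_f$ with $f(1)\le b$. It is stable under the bar involution and under $E$, and the $c_f$ with $f(1)\le b$ form a basis of it. Define $\rho:\bt_{\le b}\to\bt_{N-1}$ by $\rho(m_{bf})=m_f$, and $\rho(m_f)=0$ if $f(1)<b$.

The map $\rho$ intertwines $T_{s_{k+1}}$ with $T_{s_k}$. If $f$ is weakly increasing, then $bf$ has the fewest inversions among the words of its weight that begin with $b$. Hence $\rho(\overline{m_{bf}})=m_f=\overline{m_f}$. These elements $m_{bf}$ generate $\bt_{\le b}/\ker\rho$ under $T_{s_2},\dots,T_{s_{N-1}}$, so $\rho$ commutes with the bar involution. It follows that $\rho(c_{bf})=c_f$ for all $f$. Clearly $\rho(c_f)=0$ if $f(1)<b$.

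Finally $\rho E=E\rho$, because a change of the first letter lowers that letter, and $r_k$ depends only on the letters to the right of position $k$. Applying $\rho$ to the expansion of $Ec_{bf}$ proves the lemma.

\medskip

A {\it lattice word} is a word in which every initial segment contains at least as many letters $j$ as letters $j+1$, for every $j$.

\medskip

\noindent{\bf Lemma 2.3.} If $f$ is a lattice word of weight $\nu$, then $x_f$ has shape $\nu$ and $x_f\sim_R w_{J(\nu)}$.

\medskip

{\it Proof:} The permutation $x_f$ is a disjoint union of decreasing subsequences of lengths $\nu_1,\nu_2,\dots$, so its shape dominates $\nu$ by 1.2(b). For each $k$, the $k$-th occurrences of the letters $1,\dots,\nu'_k$ appear in increasing order. So the conjugate of the shape dominates $\nu'$. Hence the shape is $\nu$. Since $w_{J(\nu)}\le_R x_f$, the second assertion follows from 1.2(a).

\medskip

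Now let $y,w,x,u$ be as in 1.5. The word $pw$ has weight $\nu=(2n-1,2n-3,\dots,1)$. The weight $\l$ of $p\bar y$ is obtained from $\nu$ by adding 1 to $\nu_i$ and subtracting 1 from $\nu_{i+1}$. Put $J=J(\nu)$ and $z=x_{f_0}$, with $f_0$ as in 2.1.

\medskip

\noindent{\bf Proposition 2.4.} (a) The elements $x$ and $u$ have shapes $\nu$ and $\l$, and $J\subseteq L(x)$.

(b) The element $z$ is the only element of the right cell of $u$ with $J\subseteq R(z)$.

(c) $h_{z,x,u}=\mu(y,w)\,\pi_J$.

\medskip

{\it Proof:} The multiplicities of consecutive letters in $p$ differ by 2, and no letter occurs more than twice in $w$ or $\bar y$. So $pw$ and $p\bar y$ are lattice words. Lemma 2.3 gives (a).

The word $f_0$ is also a lattice word of weight $\l$, so $z\sim_R w_{J(\l)}\sim_R u$. It is weakly decreasing on each block of $\nu$, so $J\subseteq R(z)$. An element $z'\sim_R u$ is determined by $Q(z')$. If $J\subseteq R(z')$, transpose $Q(z')$ and replace the numbers of the $j$-th block by $j$. The result is a semistandard tableau with row lengths $\l$ and weight $\nu$, and it determines $Q(z')$. The $j$-th partial sums of $\l$ and $\nu$ agree for $j\ne i$. So there is only one such tableau: each letter $j$ is in row $j$, except for one letter $i+1$ at the end of row $i$. This proves (b).

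By 2.1(a) we have
$$C_zC_x=E(C_{w_J}C_x)=\pi_J\,Ec_{pw}.$$
By Lemma 2.2, the coefficient of $C_u=c_{p\bar y}$ in $Ec_{pw}$ is the coefficient of $c_{\bar y}$ in $Ec_w$. For the weight $(1,\dots,1)$, formula 2.1(a) reads $Ec_w=C_{s_i}C_w$. Also $c_{\bar y}=C_y$, since $s_iy<y$. Now (c) follows from 1.1(a).

\section{Proof of Theorems 1.6 and 1.7}

\noindent{\bf Proposition 3.1.} Let $J\subseteq K\subseteq S$ and $x,z,u\in W_K$. Assume that

(1) $J\subseteq L(x)$;

(2) $z$ is the only element of the right cell of $u$ in $W_K$ with $J\subseteq R(z)$;

(3) $h_{z,x,u}=m\,\pi_J$ for an integer $m$.

\noindent Let $d$ be the shortest element of $dW_K$. Then $\theta_{w_J}L_{dz}$ is indecomposable and
$$\theta_{x^{-1}}L_{du}\cong(\theta_{w_J}L_{dz})^{\oplus m}.$$

\medskip

{\it Proof:} Write $\theta_{x^{-1}}=\theta^{\rm out}\Phi$ as in 1.3(c), and put $M=\Phi L_{du}$.

Suppose that $L^J_g$ is a quotient of $M$. Then $\theta^{\rm out}L_g^J$ is a quotient of $\theta_{x^{-1}}L_{du}$, and by adjunction so is $L_g$. By adjunction again, $L_{du}$ is a submodule of $\theta_xL_g$. Thus $h_{g,x,du}\ne0$ and $h_{du,x^{-1},g}\ne0$, by 1.3(a). Using 1.1(b) for both coefficients, we see that $g=da$ with $a\sim_R u$ in $W_K$. Since $J\subseteq R(g)$, condition (2) gives $g=dz$. The same argument applies to a simple submodule of $M$. So the head and the socle of $M$ consist of copies of $L^J_{dz}$.

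By 1.3(a), 1.3(c) and 1.1(b), the graded multiplicity of this simple module satisfies
$$\pi_J\,[M:L^J_{dz}]=[\theta^{\rm on}\theta_{x^{-1}}L_{du}:L^J_{dz}]=h_{dz,x,du}=m\,\pi_J.$$
Hence $L^J_{dz}$ occurs $m$ times in $M$, always in degree 0. The head of $M$ is therefore in degree 0, so $M$ vanishes in negative degrees. The highest nonzero degree of $M$ lies in the socle, so $M$ also vanishes in positive degrees. A module concentrated in one degree is semisimple. Thus $M\cong(L^J_{dz})^{\oplus m}$.

Applying $\theta^{\rm out}$ gives the isomorphism. By adjunction, $\theta^{\rm out}L^J_{dz}=\theta_{w_J}L_{dz}$ has the simple head $L_{dz}$, so it is indecomposable.

\medskip

\noindent{\bf 3.2.} We prove Theorem 1.6. By Proposition 2.4 we can apply Proposition 3.1 with $K=S$ and $m=\mu(y,w)$. This gives (b), and (a) follows from 1.3(b).

\medskip

\noindent{\bf 3.3.} We prove Theorem 1.7. By [MW] we have $\mu(y,w)=4$ for
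$$y=(5,4,3,2,1,10,9,8,7,6),\qquad w=(10,5,7,8,2,9,3,4,6,1).$$
Here $s_2y<y$ and $s_2w>w$. So Theorem 1.6 gives $x,u\in\gs_{100}$ such that $\theta_{x^{-1}}L_u$ has four indecomposable summands.

Now let $g\in\gs_N$. Cut the first $100\lfloor N/100\rfloor$ positions into consecutive blocks of size 100. Let $t$ be the number of blocks on which the values of $g$ have the same relative order as those of $u$. Let $W_K\cong(\gs_{100})^t$ be the parabolic subgroup of these $t$ blocks. Then $g=d\cdot(u,\dots,u)$, with $d$ the shortest element of $gW_K$.

The elements $(x,\dots,x)$, $(z,\dots,z)$ and $(u,\dots,u)$ satisfy the hypotheses of Proposition 3.1, with $t$ copies of $J$ and with $m=4^t$. So some $\theta_hL_g$ has $4^t$ indecomposable summands. For a uniformly random $g$, the relative orders on different blocks are independent and uniform. Hence $t/N$ converges in probability to the positive number $1/(100\cdot100!)$. This proves the theorem.

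\section{Proof of Theorem 1.8}

We first find what the inclusion $V_u\subseteq V_x$ implies for $y$ and $w$. We then give an edge of the $W$-graph of $\gs_{18}$ for which this consequence fails.

\medskip

\noindent{\bf 4.1.} Let $F$ be the standard flag of $\mathbf C^N$. A flag $G=(0=G_0\subseteq G_1\subseteq\dots\subseteq G_n=\mathbf C^N)$ has {\it position} $f$ if
$$\dim (G_j\cap F_k)=\#\{l\le k\mid f(l)\le j\}\qquad\text{for all }j,k.$$
Let $Z_f^\circ$ be the set of pairs $(\gamma,G)$ such that $G$ has position $f$, the matrix $\gamma$ is strictly upper triangular, and $\gamma G_j\subseteq G_{j-1}$ for all $j$. It is a vector bundle over a Schubert cell, with fiber $\mathfrak n_{x_f}$ at the coordinate flag. Let $Z_f$ be its closure. Since flag varieties are projective, the projection $(\gamma,G)\mapsto\gamma$ maps $Z_f$ onto $V_{x_f}$.

Let $\gamma$ be nilpotent, with Jordan blocks given by the rows of a standard tableau $T$. Let $X_T$ be the closure of the set of $\gamma$-stable complete flags $G$ such that, for each $k$, the Jordan type of $\gamma|G_k$ is given by the entries $\le k$ of $T$. The $X_T$ are the irreducible components of the Springer fiber, and they have the same dimension. We have (see [St])

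\medskip

\noindent(a) For a permutation $w$, a generic $\gamma\in V_w$ has Jordan blocks given by the rows of $P(w)$. The fiber of $Z_w$ over such a $\gamma$ is $X_{P(w)}$.

\medskip

\noindent{\bf Proposition 4.2.} Let $y,w,x,u$ be as in 1.5 and assume that $V_u\subseteq V_x$. Then for every $(\gamma,G')\in Z_y$ there is $(\gamma,G)\in Z_w$ with $G_j=G'_j$ for all $j\ne i$.

\medskip

{\it Proof:} Take a generic point $(\gamma,G')$ of $Z^\circ_{p\bar y}$. By 2.4(a) and 4.1(a), we have $\dim\ker\gamma^j=\l_1+\dots+\l_j$. Hence $G'_j=\ker\gamma^j$. Since $\gamma\in V_x$, there is a flag $G$ with $(\gamma,G)\in Z_{pw}$. Then $G_j\subseteq\ker\gamma^j=G'_j$, with equality for $j\ne i$ by dimension.

Let $r$ be the length of $p$ and let $k\le r$. The number $\dim(G_j\cap F_k)$ is at most $\dim(G'_j\cap F_k)$, which is the value prescribed by $p$. It is at least this value, because $G$ is a limit of flags of position $pw$. So the position of $G$ begins with $p$.

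On pairs whose position begins with $p$, passing to the quotient by $F_r$ is a morphism. It maps $Z^\circ_{pf}$ onto $Z^\circ_f$ for every $f$. In particular it sends our pair $(\gamma,G)$ into $Z_w$, and it sends the generic points of $Z^\circ_{p\bar y}$ to a dense subset of $Z_{\bar y}$. Thus a dense set of points of $Z_{\bar y}$ differ from a point of $Z_w$ only in the $i$-th subspace. This is a closed condition, so it holds on all of $Z_{\bar y}$.

Finally, since $s_iy<y$, replacing the $i$-th subspace by the $(i+1)$-st maps $Z_y$ into $Z_{\bar y}$. The proposition follows.

\medskip

\noindent{\bf 4.3.} We write a standard tableau as the word whose $k$-th letter is the row containing $k$. Let $y,w\in\gs_{18}$ have the same tableau $Q$, with three rows of length 6, and
$$P(w)=121113122223133323,\qquad P(y)=123123121323123123.$$
Then $s_9y<y$ and $s_9w>w$. Both tableaux are fixed by evacuation, so the direction in which boundaries are read below is immaterial.

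We describe $X_{P(w)}$ and $X_{P(y)}$ in the building of $PGL_3(\mathbf C((t)))$, as in [FoKK]. Call an oriented edge {\it positive} if it is given by an inclusion of lattices of colength one, and {\it negative} if its reverse is positive. The standard apartment is $\mathbf Z^3/\mathbf Z(1,1,1)$, with origin $o$ and positive steps $\epsilon_1,\epsilon_2,\epsilon_3$. Its vertices are the vertices fixed by the diagonal torus.

Take for $\gamma$ the multiplication by $t$ on $t^{-6}\mathbf C[[t]]^3/\mathbf C[[t]]^3$. Its Springer fiber has dimension 18, and it is the variety of closed paths of 18 positive steps starting at $o$. The tableau of a path records the relative positions of its vertices with respect to $o$. A negative step can be subdivided into two positive steps, and the choices form a projective line.

Let $D$ be the regular hexagon of side 2 in the triangular lattice. Its vertices are the center $O$, the six neighbors $I_j$ of $O$ in cyclic order, the corners $A_j=2I_j$, and the midpoints $B_j=I_{j-1}+I_j$ of the sides. Indices are taken modulo 6, and $O\to I_j$ is positive for even $j$. The boundary
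$$B_4,A_4,B_5,A_5,B_6,A_6,B_1,A_1,B_2,A_2,B_3,A_3,B_4$$
has the signs $-++--++--++-$. A {\it polygon} will mean a closed path in the building with these signs and labels, and with $B_4=o$. After subdividing its six negative steps, $B_1$ is the vertex reached after nine steps.

Let $Y$ be the projective variety of maps from the vertices of $D$ to the vertices of the building that preserve positive edges and send $B_4$ to $o$. Let $Y_0\subseteq Y$ be the closure of the set of isometric maps. We claim the following.

\medskip

\noindent(a) $X_{P(w)}$ consists of the subdivisions of the boundaries of the points of $Y_0$.

\medskip

\noindent(b) $X_{P(y)}$ consists of the subdivisions of the polygons with $B_2=\dots=B_6=o$ and $A_6$ adjacent to $A_1$.

\medskip

To build an isometric map, choose in turn the edge $I_3I_4$, the vertex $O\ne B_4$, the rest of the hexagon $(I_j)$ in the link of $O$, and the other five vertices $B_j\ne O$. The $A_j$ are then determined. The resulting map is locally isometric, hence isometric. This gives an irreducible family of dimension $3+1+3+5=12$, and an isometric map is determined by its boundary. The polygons in (b) form a closed irreducible family of dimension $8+3+1=12$. So the subdivisions in each case form a component of the Springer fiber. For a generic member, the successive changes of the position relative to $o$ are
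\begin{gather*}
-\epsilon_3,\ \epsilon_1,\ \epsilon_1,\ -\epsilon_2,\ -\epsilon_3,\ \epsilon_2,\ \epsilon_2,\ -\epsilon_1,\ -\epsilon_2,\ \epsilon_3,\ \epsilon_3,\ -\epsilon_1\quad\text{in (a)},\\
-\epsilon_3,\ \epsilon_3,\ \epsilon_1,\ -\epsilon_1,\ -\epsilon_3,\ \epsilon_1,\ \epsilon_3,\ -\epsilon_1,\ -\epsilon_3,\ \epsilon_3,\ \epsilon_1,\ -\epsilon_1\quad\text{in (b)}.
\end{gather*}
A generic subdivision replaces $-\epsilon_3,-\epsilon_2,-\epsilon_1$ by the letters $12,13,23$. We get $P(w)$ and $P(y)$, which proves the claim.

\medskip

\noindent{\bf 4.4.} We recall the description of the left cell module of $w$ at $v=1$ by $\mathfrak{sl}_3$-webs, see [FrKK], [KK] and [HRT]. Signs are normalized so that a circle is 3, a bigon is twice an edge, and a square is the sum of its two resolutions. A leg of negative orientation is converted into two positive legs by attaching a fork.

\medskip

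\noindent(a) The cell module is the space of webs with 18 positive legs. The element $C_{s_k}$ acts by merging legs $k$ and $k+1$ and splitting them again. The non-elliptic webs and the dual canonical basis are both indexed by standard tableaux. The tableau of a web records the distances from the base vertex in its dual triangulation. The dual canonical basis element with tableau $P(g)$ is $C_g$.

\medskip

Let $\Omega$ be the web dual to $D$. Its vertices are the triangles
$$a_j=OI_{j-1}I_j,\quad b_j=B_jI_{j-1}I_j,\quad c_j=B_jI_jA_j,\quad d_j=A_jI_jB_{j+1}.$$
Its edges are $a_ja_{j+1}$, $a_jb_j$, $b_jc_j$, $c_jd_j$, $d_jb_{j+1}$, and it has one leg at each $c_j$ and each $d_j$. Its tableau is $P(w)$. Let $\Omega'$ consist of six arcs, joining the leg of $c_j$ to the leg of $d_j$. The following result is due to Khovanov and Kuperberg [KK], see also [FoKK].

\medskip

\noindent(b) Every non-elliptic web with at most 11 legs, of either orientation, is dual canonical. The dual canonical basis element corresponding to $\Omega$ is $\Omega-\Omega'$.

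\medskip

\noindent{\bf Lemma 4.5.} $\mu(y,w)\ne0$.

\medskip

{\it Proof:} Legs 9 and 10 are the legs of $d_6$ and $c_1$. Merge them at a new vertex $e$, and call the new leg $\ell$. This turns $\Omega'$ into a web $U$ with four arcs and one trivalent vertex, at which $\ell$ meets the legs of $c_6$ and $d_1$. The tableau of $U$ is $P(y)$.

In $\Omega$ the merging creates the square $e\,c_1b_1d_6$. Its two resolutions are mirror images. In one of them, $\ell$ is attached to $c_6$ and $a_1$ is joined to $d_1$. Now $a_1d_1b_2a_2$ is a square. Resolve it so that the leg of $d_1$ is attached to $a_6$ and $a_3$ is joined to $c_2$. Then, for $j=2,3,4,5$ in turn, resolve the square $a_{j+1}c_jd_jb_{j+1}$ so that the legs of $c_j$ and $d_j$ are joined. For $j<5$ this joins $a_{j+2}$ to $c_{j+1}$. For $j=5$ it attaches the leg of $d_1$ to $c_6$. The result is $U$.

The mirror resolution also leads to $U$. All the relations have nonnegative coefficients, so $U$ has coefficient at least 2 in the merged $\Omega$. Thus it has coefficient at least 1 in the merged $\Omega-\Omega'$. The non-elliptic webs in this expansion have 11 legs, so they are dual canonical by 4.4(b). Hence $C_y$ occurs in $C_{s_9}C_w$, and the lemma follows from 1.1(a).

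\medskip

\noindent{\bf Lemma 4.6.} There is a flag in $X_{P(y)}$ that cannot be moved into $X_{P(w)}$ by changing its ninth subspace.

\medskip

{\it Proof:} Let $(k_1,\dots,k_6)=(1,1,2,2,2,2)$. Let $\sigma$ be the polygon with $B_j=o$ and $A_j=(-1)^{j+1}\epsilon_{k_j}$ for all $j$. Since $k_1\ne k_6$, the vertices $A_6$ and $A_1$ are adjacent. So the subdivisions of $\sigma$ lie in $X_{P(y)}$.

Suppose that the lemma fails. By 4.3(a), there are points of $Y_0$ whose boundary agrees with $\sigma$ away from $B_1$. They form a projective variety stable under the diagonal torus, so one of them, say $\eta$, is fixed by the torus. All vertices of $\eta$ lie in the standard apartment.

Each $I_j$ is adjacent to $A_j$ and to at least one of $B_2,\dots,B_6$. Hence $I_j=(-1)^j\epsilon_{e_j}$ with $e_j\ne k_j$. Since $I_j$ and $I_{j+1}$ are adjacent, we also have $e_j\ne e_{j+1}$. This leaves two possibilities:
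$$(e_1,\dots,e_6)=(2,3,1,3,1,3)\quad\text{or}\quad(3,2,3,1,3,1).$$
Two distinct vertices of the same type have at most one common neighbor of each other type. In the first case $I_1\ne I_3$ and $A_1\ne I_6$. In the second case $I_2\ne I_4$ and $A_6\ne I_1$. So in both cases $O=B_1=o$. Comparing $k_j$ with $e_{j\pm1}$, we also find the following.

\medskip

\noindent(a) In the first case $A_j\ne I_{j-1}$ for all $j$, while $A_2=I_3$. In the second case $A_j\ne I_{j+1}$ for all $j$, while $A_1=I_6$.

\medskip

We now work in a neighborhood of $\eta$ in $Y$. The vertices $O$ and $B_j$ lie on the projective line of vertices adjacent to both $I_{j-1}$ and $I_j$. Choose a local coordinate on this family of lines that vanishes at $O$, and let $t_j$ be its value at $B_j$.

The link of $I_j$ is a projective plane, in which we regard $O,B_j,B_{j+1}$ as points and $I_{j-1},I_{j+1},A_j$ as lines. Locally we can write
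$$O=[\xi],\qquad B_j=[\xi+t_j\xi'],\qquad B_{j+1}=[\xi+t_{j+1}\xi''],$$
where the vectors vary regularly, $\xi,\xi'$ span $I_{j-1}$, and $\xi,\xi''$ span $I_{j+1}$. Let $\phi$ be a linear form that defines $A_j$, and put $\alpha_j=\phi(\xi')$ and $\beta_j=\phi(\xi'')$. Since $A_j$ contains $B_j$ and $B_{j+1}$, we have $\alpha_jt_j=\beta_jt_{j+1}$. Going once around the hexagon gives
$$(\alpha_1\cdots\alpha_6-\beta_1\cdots\beta_6)\,t_1=0.$$
At $\eta$ we have $\phi(\xi)=0$. So $\alpha_j(\eta)=0$ exactly when $A_j=I_{j-1}$, and $\beta_j(\eta)=0$ exactly when $A_j=I_{j+1}$. By (a), exactly one of the two products vanishes at $\eta$. Therefore $t_1=0$, that is $B_1=O$, on a neighborhood of $\eta$ in $Y$. This neighborhood contains no isometric map, which contradicts $\eta\in Y_0$.

\medskip

\noindent{\bf 4.7.} We can now prove Theorem 1.8. Apply the construction of 1.5 to the elements $y,w$ of 4.3, with $n=18$ and $i=9$. We obtain $x,u\in\gs_{324}$. By Lemma 4.5 and Theorem 1.6(a), we have $\ann L_u\subseteq\ann L_x$.

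Suppose that $V_u\subseteq V_x$. Apply Proposition 4.2 to a generic $\gamma\in V_y=V_w$. By 4.1(a), every flag in $X_{P(y)}$ can then be moved into $X_{P(w)}$ by changing its ninth subspace. This contradicts Lemma 4.6, and the proof is complete.

\medskip

One half of Conjecture (II) is not decided by our example. For $x,u\in\gs_N$, does $V_u\subseteq V_x$ always imply $\ann L_u\subseteq\ann L_x$?

\end{document}
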